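\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Pf}{Pf}

\title{Maintaining Optimal Matchings under Multiple Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give exact sensitivity oracles for weighted matching in \emph{general} graphs. Fix any constants $d$ and $\eps>0$. For a graph with real weights, we build an oracle of size $O(n^{2+\eps})$ that receives $d$ vertex failures, edge failures or edge insertions, and outputs an optimal matching of the new graph in $O(n^{1+\eps})$ time. Both exponents are optimal up to $\eps$. We also show that the exact optimal weight is determined by only $O(n^{\eps})$ probes into a table of size $O(n^{4+\eps})$. Earlier methods either read the whole graph or pay linearly in the largest weight. Compact exact oracles that read so little were known for distances in undirected graphs under edge failures [Duan and Ren, STOC'22], a very special case of matching. Our second result is in the cell-probe model, and making it time-efficient remains open.
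\end{abstract}

\section{Introduction}

An optimal solution for a network loses its value once a few links or nodes fail. Solving the problem again seems wasteful, since nearly all of the input is unchanged. A \emph{sensitivity oracle} preprocesses the network so that, for any $d$ changes, the new optimum can be found from a small part of the stored data.

Most work on exact weighted oracles concerns shortest paths. This is the first problem in a classical chain. Undirected shortest paths reduce to directed shortest paths, these reduce to bipartite matching, and that is a special case of matching in general graphs. We study the last problem in the chain. An \emph{update} deletes a vertex, deletes an edge, or inserts an edge of arbitrary weight. Given $d$ updates, we ask for a minimum-weight perfect matching of the updated graph.

\subsection{Previous Works}

Throughout, $d$ is a constant, the graph has $n$ vertices and $m$ edges, and $W$ bounds the absolute values of the weights. Three approaches are relevant.

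\begin{enumerate}[(1)]
\item Duan and Pettie \cite{DP09} handled distances in directed graphs for $d=2$. Duan and Ren \cite{DR22} handled any $d$ edge failures in undirected graphs, with size $O(dn^4)$ and query time $d^{O(d)}$. Dey and Gupta \cite{DG24} brought the size close to $n^2$. The last two oracles depend on the fact that a replacement path splits into $d+1$ original shortest paths \cite{ABKCM02}. This fact fails already for vertex failures, a case that Duan and Ren left open.
\item Van den Brand and Saranurak \cite{BS19} handled reachability and distances algebraically. Choudhary, Kumar and Saggi \cite{CKS26} extended this approach to flows, matroids and matchings. They decide whether a perfect matching \emph{exists} in constant time and $\tilde O(n^2)$ space. Weights, however, become degrees of polynomials. For example, their minimum-cost flow oracle has size $\tilde O(Wn^3)$ and query time $\tilde O(Wn)$.
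\item An optimal matching can be repaired by $O(d)$ searches of Edmonds' algorithm \cite{Edm65,BT85}. This allows any weights, but each search scans the graph and costs $O(m+n\log n)$ time \cite{Gab18}.
\end{enumerate}

\paragraph{Exact matchings?} After $d$ updates, the optimum changes along $O(d)$ alternating paths. These paths may be long, they must avoid one another, and in a non-bipartite graph a path can even obstruct itself. So a path is not only avoiding $d$ known failures. It may be avoiding $\Omega(n)$ vertices that are themselves unknown. This leads to two questions.

\begin{problem}\label{p1}
Can the new optimal matching be reported in time nearly proportional to its size, whatever the weights?
\end{problem}

\begin{problem}\label{p2}
Can its weight be recovered from few words of a data structure of size $O(n^c)$, where $c$ does not depend on $d$?
\end{problem}

\subsection{Our Results}

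The answer to both questions is yes.

\begin{theorem}\label{thm:report}
Fix $d\ge1$ and $\eps>0$. Every graph with real weights has a deterministic oracle of size $O(n^{2+\eps})$ with the following property. Given $d$ updates, in $O(n^{1+\eps})$ time it outputs a minimum-weight perfect matching of the updated graph, or reports that none exists. It can be built in $n^{O(d)}$ time.
\end{theorem}

The output has size $\Omega(n)$, and $\Omega(n^2)$ bits of space are necessary even without weights \cite{CKS26}.

\begin{theorem}\label{thm:value}
Fix $d\ge1$ and $\eps>0$. Every graph with integer weights in $[-W,W]$ can be encoded in $O(n^{4+\eps})$ words of $O(\log nW)$ bits, so that the minimum weight of a perfect matching after any $d$ updates is determined by $O(n^\eps)$ of the words. Their addresses depend only on the updates.
\end{theorem}

Theorem~\ref{thm:value} bounds the number of words read. It does \emph{not} bound the time spent computing with them, and in this respect it is weaker than the result of \cite{DR22} for undirected distances.

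Both theorems apply to maximum-weight matching: negate the weights, take two copies of the graph, and join each vertex to its copy by an edge of weight zero. They also apply to shortest paths under vertex and edge failures in directed graphs without negative cycles. Here we replace each vertex $v$ by a zero-weight edge $v^-v^+$ and each arc $(u,v)$ by an edge $u^+v^-$. A query from $s$ to $t$ deletes $s^-$ and $t^+$.

\subsection{Notation}

Insertions reduce to deletions. We try every set of disjoint inserted edges on the surviving vertices, put it in the matching, and delete its endpoints. Hence a query will be a set $D\subseteq V\cup E$ of at most $d$ failures. Let $V(D)$ consist of the failed vertices and the endpoints of the failed edges.

We assume that $n$ is large and even; if it is odd, we add a vertex that every query deletes. We also make $G$ complete, giving the missing edges weight $nW+1$. An optimum uses such an edge only if no genuine perfect matching exists.

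Call $D$ \emph{feasible} if $G-D$ has a perfect matching, and let $M_D$ be the optimal one, with ties broken lexicographically. Thus $M_D$ is the unique optimum for a slightly perturbed weight function $\tilde w$, which is the same for all $D$. We write $\chi_D\in\R^E$ for its indicator vector, $\one_i$ for a standard basis vector, and $\|\cdot\|$ for the Euclidean and operator norms.

\section{An Overview of Our Oracles}

\paragraph{Optimal matchings are sparse linear combinations.} The optimal matching can be read off the inverse of the Tutte matrix, an idea that goes back to Rabin and Vazirani \cite{RV89}; see \cite{CGS15} for the weighted case. Failures change the inverse by a matrix of low rank, as in \cite{BS19,CKS26}. We work over the reals, giving an edge of weight $w$ the entry $\tau^{w}$ for a tiny $\tau$. Up to a vanishing error, $\chi_D$ is then a combination of $O(d^2)$ fixed vectors, which are indexed by pairs of vertices in $V(D)$.

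This is not yet useful. The terms of the combination are enormous and cancel almost completely. Carrying enough digits for the cancellation is what costs $Wn$ in the algebraic oracles.

\paragraph{Removing the cancellation.} We replace each fixed vector by a fixed subspace of dimension $n^\eps$, in such a way that every $\chi_D$ becomes a sum whose terms are, up to a constant factor, \emph{no longer than the sum itself}. This step uses nothing about graphs. Afterwards $O(\log nW)$ bits of precision suffice, which leads to Theorem~\ref{thm:value}.

For Theorem~\ref{thm:report} we look at one vertex $v$ at a time. The edges of $M_D$ at $v$ form a standard basis vector, and a subspace of small dimension correlates with few of those. So each vertex of $V(D)$ contributes only $n^\eps$ possible partners for $v$, and Edmonds' algorithm can be run on a sparse graph.

\paragraph{Finding the subspaces.} We list the queries as rows, and let each term of the combination define a space of functions on the rows. Cancellation means that these spaces are nearly dependent. We first pass to a large set of rows on which certain random walks mix well. On such a set, two spaces of evenly spread functions correlate in only a few directions. An inclusion--exclusion argument extends this from two spaces to many, and the few bad directions are stored explicitly. Finally, Brouwer's theorem gives row weights under which all the functions involved are evenly spread.

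\section{Exact Matching Oracles for Failures}\label{sec:oracles}

In this section we prove Theorems~\ref{thm:report} and~\ref{thm:value}, assuming one statement of linear algebra.

Let $\Omega$ be a set of $Q$ \emph{rows}. Each row $\omega$ has $t$ \emph{cells} $x_1(\omega),\dots,x_t(\omega)$, not necessarily distinct, and a vector $u_\omega$ in a fixed Euclidean space. Call the family $(u_\omega)$ \emph{sparse} if each cell $x$ can be given a subspace $F_x$ of dimension at most $3$ so that $u_\omega\in\sum_aF_{x_a(\omega)}$ for every $\omega$.

\begin{theorem}\label{thm:cond}
Fix $t$ and $\eps>0$. Suppose that $(u_\omega)$ is sparse, or is a limit of sparse families with the same rows and cells. Then there are subspaces $L_x$ of dimension $O(Q^\eps)$ such that every row has an expansion
\[
u_\omega=v_1+\dots+v_t,\qquad v_a\in L_{x_a(\omega)},\qquad \|v_a\|=O(\|u_\omega\|).
\]
The hidden constants depend only on $t$ and $\eps$.
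\end{theorem}

Enlarging an ill-conditioned dictionary so that sparse vectors get bounded expansions was studied by Kelner, Koehler, Meka and Rohatgi \cite{KKMR23}. We know no published source for the form we need, so we prove it in Section~\ref{sec:cond}.

\subsection{The Tutte Matrix}

Order the vertices. For small $\tau>0$, let $T$ be the skew-symmetric matrix with $T_{uv}=\tau^{\tilde w(uv)}$ for $u<v$. For feasible $D$, obtain $T_D$ by removing the rows and columns of the failed vertices and zeroing the entries of the failed edges. Its Pfaffian is
\[
\Pf T_D=\sum_M\pm\tau^{\tilde w(M)},
\]
where $M$ ranges over the perfect matchings of $G-D$. The term of $M_D$ dominates as $\tau\to0$, so $T_D$ is invertible. Let $N_D$ be its inverse, padded with zeros to a $V\times V$ matrix, and let $N=T^{-1}$. Define $p_D\in\R^E$ by $p_D(uv)=T_{uv}(N_D)_{vu}$ for $uv\notin D$, and $p_D(uv)=0$ for $uv\in D$. This does not depend on the order of $u$ and $v$.

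\begin{claim}\label{cl:tutte}
We have $p_D\to\chi_D$ as $\tau\to0$. Moreover, $N_D=N+NCN$ for a matrix $C$ supported on $V(D)\times V(D)$.
\end{claim}
\begin{proof}
Outside the edges of $G-D$, both $p_D$ and $\chi_D$ vanish. For an edge $uv$ of $G-D$, differentiating $(\Pf T_D)^2=\det T_D$ gives $\partial\log|\Pf T_D|/\partial T_{uv}=(N_D)_{vu}$. Hence $p_D(uv)$ is the sum of the terms of $\Pf T_D$ that use $uv$, divided by $\Pf T_D$. This tends to $\chi_D(uv)$.

Put $C=TN_DT-T$, so that $NCN=N_D-N$. If $v\notin V(D)$, then row $v$ of $T$ agrees with row $v$ of $T_D$ on the surviving vertices. So row $v$ of $TN_D$ is $\one_v^{\top}$, and row $v$ of $C$ is zero. Column $v$ is zero too, since $C$ is skew-symmetric.
\end{proof}

\subsection{Reporting the Matching}

\begin{lemma}[Partner lists]\label{lem:lists}
There are sets $\Lambda(v,x)\subseteq V$ of size $O(n^\eps)$, for $v,x\in V$, with the following property. For every feasible $D$ and surviving vertex $v$, the partner of $v$ in $M_D$ belongs to $\Lambda(v,x)$ for some $x\in V(D)\cup\{v\}$. The sets can be computed in $n^{O(d)}$ time.
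\end{lemma}
\begin{proof}
Fix $v$. The rows are the $n^{O(d)}$ feasible sets $D$ with $v\notin D$. The cells of $D$ are the elements of $V(D)\cup\{v\}$, repeated so that there are $t=2d+1$ of them. Define $g_x\in\R^V$ by $g_x(u)=T_{vu}N_{ux}$, and let $F_x=\spn\{g_x,\one_x\}$. By Claim~\ref{cl:tutte},
\[
T_{vu}(N_D)_{uv}=g_v(u)+\sum_{x\in V(D)}(CN)_{xv}\,g_x(u).
\]
The vector $(p_D(vu))_{u\in V}$, with entry $0$ at $u=v$, differs from this one only in coordinates from $V(D)$. So these vectors form a sparse family. Their limits are the vectors $\one_u$, where $u$ is the partner of $v$ in $M_D$.

Theorem~\ref{thm:cond} gives spaces $L_x$ of dimension $O(n^\eps)$, and writes each such $\one_u$ as a sum of $t$ vectors of norm $O(1)$. One of them has $u$-th coordinate at least $1/t$. Hence the projection of $\one_u$ on the corresponding $L_x$ has norm at least a constant $c>0$. Let $\Lambda(v,x)$ contain every $u$ whose projection is this long. The squared norms of the projections of all $\one_u$ add up to $\dim L_x$, so $|\Lambda(v,x)|\le c^{-2}\dim L_x$.

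To compute such sets, find every $M_D$ and solve a linear program with variables $\xi_{v,x,u}\ge0$. It minimises $\max_{v,x}\sum_u\xi_{v,x,u}$ subject to $\sum_{x\in V(D)\cup\{v\}}\xi_{v,x,u}\ge1$ whenever $vu\in M_D$. We have just shown that the optimum is $O(n^\eps)$. Now put $u$ in $\Lambda(v,x)$ if $\xi_{v,x,u}\ge1/t$.
\end{proof}

We use the following standard facts \cite{Edm65,Gab18}. A \emph{structured matching} is a matching together with values $y(v)$ on the vertices and a laminar family of blossoms with values $z(B)\ge0$. It must satisfy
\[
w(uv)-y(u)-y(v)+\sum_{B\ni u,v}z(B)\ge0
\]
on all edges, with equality on the matched edges and on the edges of the blossoms' odd cycles. We call these $O(n)$ edges the \emph{skeleton}. A structured perfect matching is optimal and can be found in polynomial time. Given a structured matching that is not perfect, one \emph{search} takes $O(m+n\log n)$ time. It either finds a structured matching with one more edge, or shows that there is no perfect matching.

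\begin{proof}[Proof of Theorem~\ref{thm:report}]
Store the weights, the partner lists, and a structured perfect matching of $G$. Given $D$, let $H$ consist of the skeleton and all edges $vu$ with $u\in\Lambda(v,x)$ and $x\in V(D)\cup\{v\}$. Then $H$ has $O(n^{1+\eps})$ edges, and it contains $M_D$ if $D$ is feasible. So it suffices to solve the problem in $H-D$. The stored matching is structured in $H$, and we keep it structured while applying the failures.

To delete a vertex $v$, attach to it a new pendant vertex by an edge of weight zero. Make the new $y$-value low enough to satisfy the inequality. Every perfect matching must use this edge.

A failed edge outside the skeleton is simply removed. A failed skeleton edge $uv$ is first replaced by a path $u,a,b,v$ with weights $w(uv),0,0$. Match $ua$ and $bv$ if $uv$ was matched, and match $ab$ otherwise. Add $a,b$ to the blossoms that contain both $u$ and $v$, and let $Z$ be the total value of those blossoms. With $y(a)=y(v)$ and $y(b)=Z-y(v)$, all three new edges are tight. If $uv$ was on a blossom cycle, that cycle grows by two and remains alternating. Now delete $a$ and $b$ as above.

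There are $O(d)$ unmatched vertices, so $O(d)$ searches complete the query.
\end{proof}

\subsection{Recovering the Weight}

\begin{proof}[Proof of Theorem~\ref{thm:value}]
We may assume $\eps\le1$ and $W\ge1$, and we store the answer to the empty query separately. The rows are the other feasible sets $D$. The cells of $D$ are the pairs $(x,y)\in V(D)^2$, with repetitions as before. Define $g_{xy}\in\R^E$ by $g_{xy}(uv)=T_{uv}N_{vx}N_{yu}$ for $u<v$. Let $F_{xy}=\spn\{p_\emptyset,g_{xy},\one_{xy}\}$, omitting the last vector if $x=y$. By Claim~\ref{cl:tutte}, $p_D$ agrees with $p_\emptyset+\sum C_{xy}g_{xy}$ except on the failed edges. So the family $(p_D)$ is sparse.

Theorem~\ref{thm:cond} gives spaces $L_{xy}$ of dimension at most $k=O(n^{\eps/4})$, and expands each $\chi_D$ into terms of norm $O(\sqrt n)$. Take an orthonormal basis of each space, and round its entries to multiples of $\eta=(nW)^{-20}$. For any query $D$, let $\mathcal B_D$ be the set of $O(k)$ rounded vectors belonging to the pairs in $V(D)^2$. The coefficients are $O(\sqrt n)$, so for feasible $D$ the span of $\mathcal B_D$ contains a vector within $O(n^3\eta)$ of $\chi_D$.

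\emph{Testing a candidate.} For $z\in\R^E$ let $(\partial z)_v=\sum_{e\ni v}z_e$, and let $\circ$ be the entrywise product. Define
\[
\Phi_D(z)=\Bigl(z\circ z-z,\ \ \partial z-\textstyle\sum_{v\in V\setminus D}\one_v,\ \ (z_e)_{e\in D\cap E}\Bigr).
\]
The vector near $\chi_D$ has $\|\Phi_D(z)\|=O(n^4\eta)\le\sqrt\eta/2$. Conversely, suppose that $\|\Phi_D(z)\|\le2\sqrt\eta$. Then every $z_e$ is within $O(\sqrt\eta)$ of $0$ or $1$. Rounding changes each degree by $O(n\sqrt\eta)$, so it gives a perfect matching of $G-D$. The weight of this matching differs from $\langle w,z\rangle$ by $O(n^3W\sqrt\eta)<1/2$.

It is therefore enough to know, for every $z\in\spn\mathcal B_D$, the value $\langle w,z\rangle$ and an estimate of $\|\Phi_D(z)\|$ within a factor of two. We minimise $\langle w,z\rangle$ over the vectors whose estimate is at most $\sqrt\eta$, and output the nearest integer. If there is no such vector, $D$ is infeasible.

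\emph{The table.} For $z\in\spn\mathcal B_D$, the first two blocks of $\Phi_D(z)$ lie in the span of the $O(k^2)$ vectors
\begin{equation}\label{eq:basic}
(b\circ b',0),\quad(b,0),\quad(0,\partial b),\quad\bigl(0,\textstyle\sum_{u\in V}\one_u\bigr),\quad(0,\one_v),
\end{equation}
where $b,b'\in\mathcal B_D$ and $v\in D\cap V$. A random $\pm1$ matrix $S$ with $h=O(j+\log(1/\delta))$ rows satisfies $\frac12\|f\|\le\|Sf\|/\sqrt h\le2\|f\|$ on a given $j$-dimensional subspace with probability $1-\delta$ (see e.g.\ \cite{CW09}). By a union bound, one matrix with $h=O(n^{\eps/2})$ rows works for all queries.

We store the image under $S$ of every vector of the form \eqref{eq:basic}. We also store every rounded vector $b$ and its weight $\langle w,b\rangle$. This takes $O((n^2k)^2h)=O(n^{4+\eps})$ words. A query reads the $O(k^2)$ images that concern it, the weights of the vectors in $\mathcal B_D$, and their coordinates on the failed edges. That is $O(k^2h)=O(n^\eps)$ words.
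\end{proof}

\section{The Well-Conditioned Subspaces}\label{sec:cond}

We now prove Theorem~\ref{thm:cond}. Say that subspaces $(L_x)$ \emph{serve} a row if it has an expansion as in the theorem.

\begin{lemma}\label{lem:serve}
Fix $t$ and $\eps>0$, and let $Q$ be large. For every sparse family of $Q$ unit vectors, there are subspaces of dimension at most $Q^\eps$ that serve at least $Q^{1-\eps}$ rows.
\end{lemma}

The theorem follows. Discard the zero vectors and normalise the others. Apply the lemma with $\eps/3$ repeatedly to the unserved rows, and add up the subspaces. After $O(Q^{\eps/3}\log Q)$ rounds only $O(1)$ rows remain, and we add their vectors to every $L_x$. For a limit of sparse families, pass to a subsequence along which all the subspaces $L_x$ and all the terms $v_a$ converge.

From now on write $u_\omega=\sum_ag_a(\omega)$ with $g_a(\omega)\in F_{x_a(\omega)}$. We call $a\in[t]$ a \emph{position}.

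\paragraph{Warm-up.} Let $t=2$. Each coordinate of $u_\omega$, as a function of $\omega$, is a sum $y_1+y_2$. Here $y_a$ lies in a space $Y_a$ with at most three dimensions for each cell. If $Y_1$ and $Y_2$ are nearly orthogonal, there is no cancellation on average. Otherwise, join two rows when they share a cell in the same position. If $Y_1$ and $Y_2$ correlate in only a few directions in each connected component, then every cell of the component can afford to store the contribution of those directions. The rest of this section brings about this situation for all sets of positions at once.

\subsection{Choosing the Rows}

List the nonempty subsets of $[t]$ as $A_1\prec\dots\prec A_q$, in order of nondecreasing size. Let $\eps_{A_q}\le\min(\eps/5,1/100)$ be the reciprocal of an integer, and put $\eps_{A_{j-1}}=\eps_{A_j}^4$. The \emph{$B$-components} of a set of rows are its connected components when $\omega,\omega'$ are joined if $x_a(\omega)=x_a(\omega')$ for some $a\in B$.

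We shrink the set of rows by processing $B=A_q,\dots,A_1$ in turn. Start with $s=Q$. Suppose that some subset holds at least a $Q^{-\eps_B^2}$ fraction of the current rows, and has all its $B$-components of size at most $sQ^{-\eps_B}$. Then keep only that subset, replace $s$ by $sQ^{-\eps_B}$, and repeat. Let $s_B$ be the final value of $s$. There are at most $1/\eps_B$ repetitions, so processing $B$ loses a factor of at most $Q^{\eps_B}$.

Let $\Omega_1$ be the final set and $Q_1=|\Omega_1|\ge Q^{1-2\eps/5}$. Call its $B$-components \emph{$B$-blocks}. They have size at most $s_B$. The sets processed after $B$ lose a factor of at most $Q^{2\eps_B^4}$, so the stopping rule gives:
\begin{equation}\label{eq:sat}
\text{if all $B$-components of $Z\subseteq\Omega_1$ have size at most $s_BQ^{-\eps_B}$, then }|Z|\le Q^{-0.9\eps_B^2}Q_1.
\end{equation}

Let $J_A(\omega,\omega')=1/s_A$ if the two rows are in the same $A$-block, and $0$ otherwise. This matrix and its principal submatrices do not increase the $\ell_1$ or $\ell_2$ norm.

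\begin{claim}\label{cl:mix}
There is $\Omega_2\subseteq\Omega_1$ with $(1-o(1))Q_1$ rows such that the following hold.
\begin{enumerate}[(a)]
\item If $B=\{a\}$, then at most $Q^{\eps_B}Q_1/s_B$ cells occur in position $a$.
\item Let $A,A'$ be proper subsets of $B$ with $A\cup A'=B$, and let $p=4/\eps_B^2$. With the matrices restricted to $\Omega_2$, every $\omega\in\Omega_2$ satisfies
\[
\|(J_AJ_{A'})^p\one_\omega\|^2\le\theta,\qquad\text{where }\theta=Q^{2\eps_B}/s_B.
\]
\end{enumerate}
\end{claim}
\begin{proof}
Both properties survive the deletion of rows, so we treat the $O(1)$ requirements one at a time. For (a), delete the $B$-blocks of size at most $s_BQ^{-\eps_B}$. They hold $o(Q_1)$ rows by \eqref{eq:sat}.

For (b) we find a small non-expanding set, following Arora, Barak and Steurer \cite{ABS15}. Suppose that $\omega$ violates (b) among the remaining rows. Apply the $2p$ factors to $\one_\omega$ one by one. The squared norm starts at $1$ and stays above $\theta\ge1/Q$, so some step after the first loses a factor of at most $Q^{1/p}$. Let $f$ and $g=Jf$ be the vectors before and after that step, and put $\kappa=Q^{-2/p}=Q^{-\eps_B^2/2}$. Then $f,g\ge0$ and
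\[
\|f\|_1\le1,\qquad\|f\|^2>\theta,\qquad\kappa\|f\|^4\le\|g\|^4\le\|f\|^4.
\]
One of $f,g$ is constant on $A$-blocks and the other on $A'$-blocks.

Since $g$ is constant on the blocks of $J$, we have $Jg\le g$ entrywise. So $\langle f,g\rangle\ge\langle f,Jg\rangle=\|g\|^2$. Also $\langle f,g\rangle=\langle\min(f,g),\max(f,g)\rangle$ and $\|\max(f,g)\|^2\le2\|f\|^2$. By Cauchy--Schwarz, $\|\min(f,g)\|^2\ge\kappa\|f\|^2/2$.

Let $S_\xi=\{f>\xi\}$, $S'_\xi=\{g>\xi\}$ and $\xi_0=\kappa\theta/8$. Since $\xi|S_\xi|\le1$,
\[
\int_{\xi_0}^\infty2\xi\,|S_\xi\cap S'_\xi|\,d\xi\ \ge\ \|\min(f,g)\|^2-2\xi_0\ \ge\ \frac\kappa4\|f\|^2\ \ge\ \frac\kappa8\int_{\xi_0}^\infty2\xi\,|S_\xi\cup S'_\xi|\,d\xi.
\]
So some $\xi\ge\xi_0$ has $|S_\xi\cap S'_\xi|\ge\frac\kappa8|S_\xi\cup S'_\xi|>0$. The intersection has at most $1/\xi_0\le s_BQ^{-\eps_B}$ rows. Add the intersection to a set $Z$, delete the union, and repeat while a violation exists.

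No remaining row shares an $A$-block or an $A'$-block with the intersection. Hence different intersections lie in different $B$-components of $Z$, and \eqref{eq:sat} applies. The number of deleted rows is at most $8|Z|/\kappa\le8Q^{-0.4\eps_B^2}Q_1=o(Q_1)$.
\end{proof}

\subsection{The Rank Bound}

Fix $\Gamma\subseteq\Omega_2$ and positive weights $\mu$ on $\Gamma$. Let $Y_a\subseteq\R^\Gamma$ be the space of functions
\[
\omega\mapsto\mu(\omega)\,\bigl\langle g_a(\omega),\,h(x_a(\omega))\bigr\rangle,
\]
where $h$ assigns an arbitrary vector to each cell. It is a direct sum over the cells, and the summand of a cell has dimension at most $3$ and is supported on that cell's rows. Let $\Pi_A$ be the orthogonal projection on $Y_A=\sum_{a\in A}Y_a$, with $\Pi_\emptyset=0$. As in the Hoeffding decomposition, define
\[
\Delta_B=\sum_{A\subseteq B}(-1)^{|B\setminus A|}\Pi_A,\qquad\text{so that}\qquad\Pi_B=\sum_{A\subseteq B}\Delta_A.
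\]
A \emph{word} is a product $\Psi=\Delta_{C_1}\cdots\Delta_{C_j}$ with $1\le j\le t$ and all $C_i\ne\emptyset$. Its \emph{scope} is $\bigcup_iC_i$. It is \emph{mixed} if every $C_i$ is a proper subset of the scope. The number of words and their norms are bounded in terms of $t$.

Choose constants $\gamma_1<\dots<\gamma_t=2^{-t-1}$, each sufficiently small compared with the next, depending only on $t$. Let $\phi_k:\R\to[0,1]$ be continuous, equal to $0$ below $\gamma_k^2/2$ and to $1$ above $\gamma_k^2$. Define
\[
\Sigma_B=\sum_{\Psi\text{ of scope }B}\Psi\Psi^\top,\qquad R_B=\phi_{|B|}(\Sigma_B).
\]
The matrix $R_B$ is symmetric with eigenvalues in $[0,1]$, and its range lies in $Y_B$. It is block-diagonal with respect to the $B$-blocks, because every $\Pi_A$ with $A\subseteq B$ is. Also $\|(I-R_B)\Sigma_B(I-R_B)\|\le\gamma_{|B|}^2$, and the transpose of a word is a word. So for every word of scope $B$,
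\begin{equation}\label{eq:absorb}
\|\Psi-R_B\Psi\|\le\gamma_{|B|}\qquad\text{and}\qquad\|\Psi-\Psi R_B\|\le\gamma_{|B|}.
\end{equation}

Put $r_B=Q^{4\eps_B}$ and $\rho_B=Q^{3\eps_B}Q_1/s_B$. Call $R_B$ \emph{flat} if all its diagonal entries are at most $3r_B/s_B$.

\begin{claim}\label{cl:rank}
If $R_A$ is flat for every $A\prec B$, then $\rank R_B=O(\rho_B)$.
\end{claim}
\begin{proof}
For $|B|=1$ this follows from Claim~\ref{cl:mix}(a). Let $|B|\ge2$ and $\gamma=\gamma_{|B|-1}$. Call an operator \emph{negligible} if it is the sum of one of rank $O(\rho_B)$ and one of norm $O(\gamma)$, where the constant in the norm depends only on $t$ and not on the $\gamma_k$. We will show that all words of scope $B$ are negligible. Then $\Sigma_B$ has only $O(\rho_B)$ eigenvalues above $O(\gamma^2)<\gamma_{|B|}^2/2$, which proves the claim.

\emph{Step 1: mixed words.} Let $A,A',p,\theta$ be as in Claim~\ref{cl:mix}(b). Since $R_A$ is positive semidefinite, block-diagonal and flat, $|R_A|\le3r_AJ_A$ entrywise. The same holds for $A'$. We have $(r_Ar_{A'})^{2p}\le Q^{64\eps_B^2}\le Q^{\eps_B}$, so the Frobenius norm satisfies
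\[
\|(R_AR_{A'})^p\|_F^2\le(9r_Ar_{A'})^{2p}\,Q_1\theta=O(\rho_B).
\]
The eigenvalues $\lambda_i$ of $R_AR_{A'}$ are the squared singular values of $R_A^{1/2}R_{A'}^{1/2}$. These singular values dominate those of $R_AR_{A'}$, because the square roots are contractions. By Schur's inequality, $\sum_i\lambda_i^{2p}=O(\rho_B)$. So only $O(\rho_B)$ singular values of $R_AR_{A'}$ exceed $\gamma$, and $R_AR_{A'}$ is negligible.

Write a mixed word of scope $B$ as $\Psi_1\Delta_{A'}\Psi_2$, where $\Psi_1$ is the longest prefix whose scope $A$ is not $B$, and $\Psi_2$ may be empty. By \eqref{eq:absorb}, the word is within $O(\gamma)$ of $\Psi_1R_AR_{A'}\Delta_{A'}\Psi_2$. Hence it is negligible.

\emph{Step 2: $\Delta_B\Pi_C$ is negligible for $C\subsetneq B$.} For each $S\subseteq B$ we have $\Pi_S\Pi_{C\cap S}=\Pi_{C\cap S}$. Multiply by $(-1)^{|B\setminus S|}$ and sum over $S$. The right side cancels, since $C$ misses an element of $B$. Expanding the left side gives
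\[
\sum_{A\subseteq B,\ A'\subseteq C,\ A\cup A'=B}\Delta_A\Delta_{A'}=0.
\]
The terms with $A=B$ add up to $\Delta_B\Pi_C$. The other terms are mixed words of scope $B$.

\emph{Step 3: $\Delta_B$ is negligible.} A \emph{splitting} of $y\in Y_B$ is a tuple $z=(z_c)_{c\in B}$ with $z_c\in Y_{B-c}$ and $\sum_cz_c=y$. Splittings exist because $|B|\ge2$. A \emph{sweep} at $b\in B$ subtracts $\Pi_{B-b-c}z_c$ from $z_c$ and adds it to $z_b$, for every $c\ne b$. The result $z'$ is again a splitting of $y$, and
\[
z'_c=(\Pi_{B-c}-\Pi_{B-b-c})z_c=\sum_{C:\ b\in C\subseteq B-c}\Delta_Cz_c\quad(c\ne b),\qquad z'_b=y-\sum_{c\ne b}z'_c.
\]
Sweep once at every $b\in B$. This turns $z$ into a splitting $Kz+K_0y$, where $\|K_0\|$ is bounded in terms of $t$. Each block entry of $K$ is a signed sum of boundedly many words. In each of these words, the sweep at $b$ contributes a factor $\Delta_C$ with $b\in C\ne B$. So the words are mixed and have scope $B$. By Step~1, $K=K'+K''$ with $\|K'\|\le1/2$ and $\rank K''=O(\rho_B)$.

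Let $z$ be the splitting of $y$ of least norm. It depends linearly on $y$. If $K''z=0$, minimality gives $\|z\|\le\|z\|/2+\|K_0y\|$, so $\|z\|\le2\|K_0\|\,\|y\|$. Moreover,
\[
\Delta_By=\sum_{c\in B}\Delta_B\Pi_{B-c}z_c.
\]
By Step~2, after $O(\rho_B)$ further linear conditions on $y$ this has norm $O(\gamma)\|z\|$. Thus $\Delta_B$ has norm $O(\gamma)$ on a subspace of codimension $O(\rho_B)$ in $Y_B$. It vanishes on $Y_B^\perp$, so it is negligible.

A word of scope $B$ is either mixed or has $\Delta_B$ as a factor, so we are done.
\end{proof}

\subsection{Choosing the Weights}

Flatness can fail when a function is concentrated on a few rows. For a single subspace, this can be repaired by lowering the weights of a few rows \cite{CLMMPS15}. We need to do so for all the $R_B$ simultaneously.

\begin{claim}\label{cl:flat}
There are $\Gamma\subseteq\Omega_2$ and weights $\mu:\Gamma\to(0,1]$ such that every $R_B$ is flat and $(1-o(1))Q_1$ rows have weight exactly $1$.
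\end{claim}
\begin{proof}
For weights $\mu$ on $\Omega_2$, let $\ell_j(\omega)=R_{A_j}(\omega,\omega)\,s_{A_j}/r_{A_j}$, computed on all of $\Omega_2$. Write $\ell_j^\Gamma$ for the same quantity computed on a subset $\Gamma$. Define
\[
\sigma(\omega)=\max_{1\le j\le q}\ (q+1-j)\cdot\min\{1,\max\{0,\ell_j(\omega)-1\}\}.
\]
The weights act on each $Y_A$ by an invertible diagonal matrix, so $\sigma$ is continuous in $\mu$. For any $\beta>0$, Brouwer's theorem on $[e^{-\beta q},1]^{\Omega_2}$ gives weights with $\mu(\omega)=e^{-\beta\sigma(\omega)}$ for all $\omega$.

For $j=1,\dots,q+1$, choose $c_j\in(q+1-j,\,q+2-j)$ at distance at least $1/(2Q+2)$ from every value of $\sigma$. Let $\Gamma_j=\{\omega:\sigma(\omega)<c_j\}$. Every weight inside $\Gamma_j$ is at least $e^{\beta/(Q+1)}$ times every weight outside. We assert that if $\beta$ is large enough, then
\begin{equation}\label{eq:split}
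|\ell_i^{\Gamma_j}(\omega)-\ell_i(\omega)|\le1/2\qquad\text{for all $i,j$ and $\omega\in\Gamma_j$.}
\end{equation}
Indeed, write the unweighted space $Y_A$ as $Y'\oplus Y''$, where $Y''$ consists of its functions that vanish on $\Gamma_j$. On $Y'$, the norm outside $\Gamma_j$ is at most a constant times the norm inside. This constant can be chosen independently of $\beta$, since there are finitely many subsets. After weighting, the ratio therefore tends to zero as $\beta\to\infty$. So $\Pi_A$ becomes arbitrarily close to the direct sum of the projection computed on $\Gamma_j$ and a projection on the other rows. Each $R_B$ is a uniformly continuous function of the projections, and this function respects direct sums. This proves \eqref{eq:split}.

If $\omega\in\Gamma_j$ and $i<j$, then $\sigma(\omega)<q+1-i$, so $\ell_i(\omega)<2$. By \eqref{eq:split}, the matrices $R_{A_1},\dots,R_{A_{j-1}}$ computed on $\Gamma_j$ are flat. In particular, all of them are flat on $\Gamma=\Gamma_{q+1}$.

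It remains to count the rows with $\sigma(\omega)>0$. Assign such a row to the least $j$ with $\ell_j(\omega)>1$. Then $\sigma(\omega)\le q+1-j$, so $\omega\in\Gamma_j$ and $\ell_j^{\Gamma_j}(\omega)\ge1/2$. Apply Claim~\ref{cl:rank} on $\Gamma_j$ with $B=A_j$. The trace of $R_B$ is at most its rank, so the number of rows assigned to $j$ is
\[
O(\rho_Bs_B/r_B)=O(Q^{-\eps_B}Q_1)=o(Q_1).
\]
All other rows of $\Omega_2$ have $\sigma=0$. They lie in $\Gamma$ and have weight $1$.
\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Lemma~\ref{lem:serve}]
Take $\Gamma$ and $\mu$ from Claim~\ref{cl:flat}. By Claim~\ref{cl:rank}, $\rank R_A=O(\rho_A)$ for all $A$. The operator $P=\sum_{A\ne\emptyset}R_A\Delta_A$ maps $Y_{[t]}$ into itself. By \eqref{eq:absorb}, $\|\Pi_{[t]}-P\|\le2^t\gamma_t=1/2$. So $P$ has an inverse of norm at most $2$ on $Y_{[t]}$.

Let $U$ be the matrix with rows $\mu(\omega)u_\omega$ for $\omega\in\Gamma$. Its columns lie in $Y_{[t]}$, as we see by letting $h$ assign the same standard basis vector to every cell. Therefore
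\[
U=\sum_{A\ne\emptyset}U_A,\qquad\text{where }U_A=R_A\Delta_AP^{-1}U\text{ and }\|U_A\|_F^2=O(Q_1).
\]
By Markov's inequality, for all but $Q_1/2$ rows $\omega$, every row vector $U_A(\omega)$ has norm $O(1)$.

Call an $A$-block \emph{good} if the corresponding diagonal block of $R_A$ has rank at most $r_A$. The rows of $U_A$ in a good block span a space of dimension at most $r_A$. The other $A$-blocks hold at most $s_A\rank(R_A)/r_A=o(Q_1)$ rows.

Now fix $A$ and let $a=\min A$. For each cell $x$, the rows with $x_a(\omega)=x$ lie in a single $A$-block. If that block is good, add the span of its rows of $U_A$ to $L_x$. Over all $A$, this gives $\dim L_x\le2^tQ^{4\eps/5}\le Q^\eps$.

Suppose that a row has weight $1$, lies only in good blocks, and has $\|U_A(\omega)\|=O(1)$ for all $A$. Then it is served by $v_a=\sum_{A:\,\min A=a}U_A(\omega)$. There are at least $(1/2-o(1))Q_1\ge Q^{1-\eps}$ such rows.
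\end{proof}

\section{Conclusions and Open Problems}

After a constant number of updates, an optimal matching in a general graph can be reported in $O(n^{1+\eps})$ time from $O(n^{2+\eps})$ space, and its weight is determined by $O(n^\eps)$ stored words. Three questions remain.

\begin{enumerate}
\item Can the weight be \emph{computed} in $O(n^\eps)$ time? Our decoder searches a space of dimension $n^{\eps/4}$ for its best $0/1$ point, and we have no efficient way to do that.
\item Can the partner lists be found in $O(n^c)$ time with $c$ independent of $d$? As in \cite{DR22}, our preprocessing goes through all failure sets.
\item What happens when $d$ grows with $n$? The parameters in Section~\ref{sec:cond} deteriorate very quickly, so our bounds are meaningful only for constant $d$.
\end{enumerate}

\end{document}
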